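\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\kk}{\mathfrak k}
\newcommand{\tf}{\mathfrak t}
\newcommand{\dd}{\mathfrak d}
\newcommand{\rr}{\mathfrak r}
\newcommand{\lf}{\mathfrak l}
\newcommand{\cc}{\mathfrak c}
\newcommand{\wG}{\widetilde G}
\newcommand{\wg}{\widetilde{\mathfrak g}}
\newcommand{\e}{\mathbf e}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
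\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Multiplicities of discrete series]{Eisenstein Integrals and Kobayashi's Finite Multiplicity Conjecture for Discrete Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H\subset G$ be connected linear reductive groups, both having discrete series. Kobayashi conjectured that, if $H$ is a symmetric subgroup, a discrete series representation of $H$ occurs only finitely often in the restriction of a discrete series representation of $G$. We prove that this finiteness holds, for $H$ symmetric or not, exactly when a minimal parabolic subgroup of $H$ has an open orbit on the real flag manifold of $G$. So the conjecture fails for $\SO_0(2,1)\subset\SU(2,1)$. It also fails for tensor products, for every noncompact simple group with discrete series which is not locally isomorphic to $\SO(2k,1)$. We give in addition a geometric criterion which decides finiteness far out on each ray of parameters. The analytic tool is the Eisenstein integral of Flensted-Jensen and Sun.
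\end{abstract}

\maketitle

\section{Introduction and notations}

\subsection{Reductive groups}
By a reductive group we mean a closed connected subgroup $G$ of some $\GL(\ell,\R)$ which is stable under $\theta(g)={}^tg^{-1}$. Let $K$ be the group of fixed points of $\theta$, and let $\g_0=\kk_0+\p_0$ be the Cartan decomposition. We say that $G$ has \emph{equal rank} if a maximal torus $T$ of $K$ is a Cartan subgroup of $G$. In that case the center of $G$ is compact, $G$ is the identity component of a real algebraic group, and $G$ has discrete series. An element of $\g_0$ is \emph{regular elliptic} if it is conjugate to a regular element of $\tf_0$. Such elements form an open set.

\subsection{Conventions}
Real Lie algebras carry a subscript $0$, which is dropped on complexification. The symbol $\perp$ refers to the invariant form $B(X,Y)=\Tr(XY)$. The norm $|X|$ comes from the inner product $(X,Y)=-B(X,\theta Y)$. Compact groups have Haar measure of mass one. The letters $C$ and $c$ stand for positive constants, which may change from line to line. They do not depend on the integers $n$ and $j$ unless a subscript says so.

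\subsection{Notations}\label{S:not}
Let $G$ have equal rank. A \emph{weight} is the differential of a character of $T$. We extend it to $\g$ by zero on the root spaces. A regular weight $\Lambda$ determines a positive root system. Let $\rho_c$ and $\rho_{nc}$ be the half sums of the compact and the noncompact positive roots. For large $n$, denote by $\Pi_n$ the discrete series representation with Harish-Chandra parameter $n\Lambda+\rho_c-\rho_{nc}$. Its lowest $K$ type has highest weight $n\Lambda$. Let $v_n$ be a unit highest weight vector in this $K$ type, and put
\[
 c_n(g)=\la\Pi_n(g)v_n,v_n\ra .
\]

Now let $H\subset G$ be two reductive groups, each of equal rank. We do not assume that $H$ and $G$ have the same rank. Let $P_H\subset H$ and $P\subset G$ be minimal parabolic subgroups. For discrete series representations $\pi$ of $G$ and $\sigma$ of $H$, write
\[
 [\pi:\sigma]=\dim\Hom_H(\sigma,\pi|_H)
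\]
for the multiplicity of $\sigma$ as a Hilbert space summand of $\pi|_H$. Put
\[
 \wG=G\times H,\qquad D=\{(h,h)\mid h\in H\}.
\]
We view $\wG$ as a group of block diagonal matrices. A regular weight $\Lambda$ of $\wG$ gives representations
\[
 \Pi_n=\pi_n\boxtimes\overline{\sigma}_n ,
\]
where $\pi_n$ and $\sigma_n$ belong to the discrete series of $G$ and $H$.

\subsection{Multiplicities in the discrete spectrum}
Harish-Chandra's admissibility theorem says that $[\pi:\sigma]$ is finite when $H=K$. Kobayashi proved finiteness when $H$ is a symmetric subgroup and the Harish-Chandra module of $\pi$ is discretely decomposable under $H$ \cite{Ko1}. In \cite{Ko2} he gave an example of infinite multiplicity for the symmetric pair $(\SO(5,\C),\SO(3,2))$, where the larger group has no discrete series. He conjectured that $[\pi:\sigma]$ is finite for all symmetric pairs when $\pi$ and $\sigma$ are in the discrete series. A sufficient condition was obtained by B.~Harris, He and \'Olafsson \cite{HHO}.

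Kobayashi and T.~Oshima \cite[Theorem C]{KO} settled the corresponding question for the class of all irreducible admissible smooth representations. The spaces $\Hom_H(\pi^\infty,\sigma^\infty)$ are finite dimensional for all such pairs if and only if $P_H$ has an open orbit on $G/P$. Their infinite multiplicities are constructed from principal series. They do not give Hilbert space summands of a discrete series representation, and we know of no earlier counterexample to the conjecture. Our main result shows that the discrete series alone detects the orbit condition.

\begin{theorem}\label{T:main}
The following are equivalent.
\begin{enumerate}
\item $[\pi:\sigma]<\infty$ for all discrete series representations $\pi$ of $G$ and $\sigma$ of $H$.
\item $P_H$ has an open orbit on $G/P$.
\end{enumerate}
If they fail, then $[\pi:\sigma]=\infty$ for infinitely many pairs $(\pi,\sigma)$.
\end{theorem}

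The symmetric pairs which satisfy (2) were listed by Kobayashi and Matsuki \cite{KM}. So the conjecture is now decided for every symmetric pair of equal rank groups. For $(\SU(2,1),\SO_0(2,1))$ we have $\dim P_H=2$ and $\dim G/P=3$, and the conjecture is false. For $G$ simple and noncompact, the pair $(G\times G,G)$ is on the list only if $G$ is locally isomorphic to some $\SO(k,1)$. This gives the following.

\begin{corollary}
Let $G$ be a noncompact simple group of equal rank. Some tensor product of two discrete series representations of $G$ contains a third one infinitely often if and only if $G$ is not locally isomorphic to any $\SO(2k,1)$.
\end{corollary}

We deduce Theorem \ref{T:main} from a criterion for a single ray. For a regular weight $\Lambda$ of $\wG$, define a function on $D\backslash\wG$ by
\[
 \kappa_\Lambda(y)=\max\{\,|\Lambda(Z)|\mid Z\in\Ad_{y^{-1}}\dd_0,\ |Z|\le1\,\}.
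\]
Call $\Lambda$ \emph{escaping} if $\kappa_\Lambda(y_j)\to0$ for some sequence $y_j$ which leaves every compact subset of $D\backslash\wG$. The zero set of $\kappa_\Lambda$, divided by the compact Cartan subgroup, is the symplectic reduction of the coadjoint orbit of $\Lambda$ by $D$. If this reduced space is not compact, then $\Lambda$ is escaping.

\begin{theorem}\label{T:ray}
Let $\Lambda$ be a regular weight of $\wG$.
\begin{enumerate}
\item If $\Lambda$ is escaping, there is an integer $N\ge1$ such that $[\pi_n:\sigma_n]=\infty$ for all large multiples $n$ of $N$.
\item If $\Lambda$ is not escaping, then $[\pi_n:\sigma_n]<\infty$ for all large $n$.
\end{enumerate}
\end{theorem}

The starting point is the formula of Flensted-Jensen \cite{FJ} and Sun \cite{Su} for the matrix coefficients of a lowest $K$ type. It comes from the dual Riemannian symmetric space, and it is an average over $K$ with a positive weight. Li \cite{Li}, M.~Harris and Li \cite{HL}, and Sun \cite[\S7.8]{Su} used this positivity to show that certain periods are nonzero, which produces finitely many embeddings. We use it to see that $c_n$ concentrates on $T$ like a Gaussian. Then we integrate $c_n$ over conjugates of $D$ which move off to infinity.

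Some other ideas are borrowed. Periods of localized vectors are central to the work of Nelson and Venkatesh \cite{NV}. Our Proposition \ref{P:period} is a version, along a given ray, of an existence theorem of B.~Harris and Y.~Oshima \cite{HO}, which they proved by a different method. The passage to limits of subgroups is modelled on the boundary degenerations of \cite{SV}. In Section \ref{S:main} we use a real variant of an argument of Ginzburg \cite{Gi}, and the contracting action on a Slodowy slice \cite{Sl}.

\section{Eisenstein integrals with a large parameter}\label{S:eis}

In this section and the next, $G$ is any reductive group of equal rank. The results will be applied to $\wG$.

\subsection{The integral}
Fix a regular weight $\Lambda$. Choose $n_0$ such that $\Pi_n$ is defined for $n\ge n_0$ and $\mu_0=n_0\Lambda+2\rho_c$ is dominant.

For a dominant weight $\mu$, take the irreducible finite dimensional representation of $G$ with highest weight $\mu$. Give it an inner product for which $\kk_0$ is skew adjoint and $\p_0$ is self adjoint. Let $\e_\mu$ be a unit highest weight vector, and put
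\[
 \chi_\mu(X)=\la\exp(-X)\e_\mu,\e_\mu\ra\quad(X\in\p_0),\qquad
 \tau(k)=\la k\e_\Lambda,\e_\Lambda\ra\quad(k\in K).
\]
Then $\chi_\mu>0$ and $\chi_{\mu+\nu}=\chi_\mu\chi_\nu$. The lowest $K$ type of $\Pi_n$ is the $K$ module generated by $\e_\Lambda^{\otimes n}$, so $c_n=\tau^n$ on $K$. Let $d_n$ be the dimension of this $K$ type.

\begin{proposition}[{\cite[\S6.4]{Su}}]\label{P:eis}
For $k\in K$ and $X\in\p_0$,
\begin{equation}\label{E:eis}
 c_n(k\exp X)=d_n\int_K\chi_{n\Lambda+2\rho_c}(\Ad_lX)^{-1}\,\tau(kl^{-1})^n\,\tau(l)^n\,dl .
\end{equation}
\end{proposition}

To compare with \cite{Su}, note that $\Pi_n=A_\q(\lambda)$, where $\q$ is the positive Borel subalgebra and $\lambda=n\Lambda-2\rho_{nc}$. Write $l\exp(X/2)=n'yu$ in the complexification of $G$, with $n'$ in the unipotent radical, $y\in T_\C$, and $u$ in the compact form. The weight in Sun's formula is $|y^\mu|^2$, where $\mu=\lambda+2\rho=n\Lambda+2\rho_c$. Applying $(l\exp(X/2))^{-1}$ to $\e_\mu$ shows that $|y^\mu|^{-2}=\chi_\mu(\Ad_lX)$.

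\subsection{Three estimates}
Let $d(k)$ be the distance from $k\in K$ to $T$ in a bi-invariant metric. For $g=k\exp X$, put
\[
 |g|=|X|,\qquad r(g)=|X|+d(k).
\]
Thus $|g|$ is the distance in $G/K$ from the base point to its translate by $g$. Near $T$, the function $r$ is comparable to the distance to $T$.

\begin{proposition}\label{P:est}
Let $n\ge2n_0$.
\begin{enumerate}
\item $|c_n(g)|\le C\exp\bigl(-cn\min(r(g),r(g)^2)\bigr)$ for all $g\in G$.
\item Let $Z=Y+X$ with $Y\in\kk_0$ and $X\in\p_0$. If $\Lambda(Z)=0$, then
\[
 \lim_{n\to\infty}c_n(\exp(Z/\sqrt n))=\exp\bigl(-\tfrac12\|Y\e_\Lambda\|^2-\tfrac12\|X\e_\Lambda\|^2\bigr).
\]
\item $\|\Pi_n(Z)v_n-n\Lambda(Z)v_n\|\le C\sqrt n\,|Z|$ for all $Z\in\g_0$.
\end{enumerate}
\end{proposition}

We need a lemma on the two kinds of factors in \eqref{E:eis}.

\begin{lemma}\label{L:factors}
For $X\in\p_0$ and $k\in K$ we have
\[
 \chi_\mu(X)\ge\cosh\|X\e_\mu\|,\qquad
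 \chi_\mu(X)=1+\tfrac12\|X\e_\mu\|^2+O(|X|^4),
\]
\[
 \|X\e_\Lambda\|\ge c|X|,\qquad |\tau(k)|\le e^{-c\,d(k)^2}.
\]
\end{lemma}

\begin{proof}
The involution $\theta$ fixes $\tf$ pointwise, so it is induced by an element of $T$. This element multiplies $\e_\mu$ by a scalar. Hence $\chi_\mu$ is even, and
\[
 \chi_\mu(X)=\la\cosh(X)\e_\mu,\e_\mu\ra .
\]
This gives the Taylor expansion. Jensen's inequality for the convex function $t\mapsto\cosh\sqrt t$ gives the first inequality.

Since $\Lambda$ is regular, the negative root vectors send $\e_\Lambda$ to nonzero orthogonal vectors. So $X\e_\Lambda\ne0$ for $0\ne X\in\p_0$. For the same reason $k\mapsto\C\,k\e_\Lambda$ embeds $K/T$ in projective space. The last inequality follows, because $|\tau(k)|$ is the cosine of the Fubini--Study distance between $\C\,k\e_\Lambda$ and $\C\,\e_\Lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{P:est}}
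By Lemma \ref{L:factors},
\[
 \chi_{n\Lambda+2\rho_c}(\Ad_lX)=\chi_\Lambda(\Ad_lX)^{n-n_0}\chi_{\mu_0}(\Ad_lX)\ge\cosh(c|X|)^{n/2}.
\]
Since $d(k)\le d(kl^{-1})+d(l)$, we also have
\[
 |\tau(kl^{-1})\tau(l)|^n\le e^{-cn\,d(k)^2}e^{-cn\,d(l)^2}.
\]
Weyl's dimension formula gives $d_n=O(n^{\dim(K/T)/2})$. So the measures
\begin{equation}\label{E:meas}
 d_n\,e^{-cn\,d(l)^2}\,dl
\end{equation}
have bounded mass, and their mass outside any neighborhood of $T$ tends to zero. Now \eqref{E:eis} gives
\[
 |c_n(k\exp X)|\le C\cosh(c|X|)^{-n/2}e^{-cn\,d(k)^2},
\]
which implies (1).

For (2), write $\exp(Z/\sqrt n)=k_n\exp X_n$. As $[\kk_0,\p_0]\subset\p_0$, the Campbell--Hausdorff formula shows that
\[
 k_n=\exp\bigl(Y/\sqrt n+O(n^{-3/2})\bigr),\qquad X_n=X/\sqrt n+O(n^{-1}).
\]
Therefore $\chi_{n\Lambda+2\rho_c}(\Ad_lX_n)^{-1}$ converges, uniformly in $l$, to
\[
 \exp\bigl(-\tfrac12\|(\Ad_lX)\e_\Lambda\|^2\bigr).
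\]
On $T$ this function is the constant $\exp(-\frac12\|X\e_\Lambda\|^2)$. The complex measure $d_n\tau(k_nl^{-1})^n\tau(l)^n\,dl$ is dominated by \eqref{E:meas}. Its total integral is $\tau(k_n)^n$, by \eqref{E:eis} with $X=0$. Hence
\[
 c_n(k_n\exp X_n)=\exp\bigl(-\tfrac12\|X\e_\Lambda\|^2\bigr)\,\tau(k_n)^n+o(1).
\]
Finally $\Lambda(Y)=\Lambda(Z)=0$, so
\[
 \tau(k_n)=1-\|Y\e_\Lambda\|^2/2n+O(n^{-3/2}).
\]
This proves (2).

It is enough to prove (3) on $\kk_0$ and on $\p_0$. For $Y\in\kk_0$, the identification of $v_n$ with $\e_\Lambda^{\otimes n}$ shows that the square of the left side is $n\|Y\e_\Lambda-\Lambda(Y)\e_\Lambda\|^2$. For $X\in\p_0$ we have $\Lambda(X)=0$. Differentiating \eqref{E:eis} twice along $\exp(tX)$ gives
\[
 \|\Pi_n(X)v_n\|^2=d_n\int_K\Bigl((n-n_0)\|(\Ad_lX)\e_\Lambda\|^2+\|(\Ad_lX)\e_{\mu_0}\|^2\Bigr)|\tau(l)|^{2n}\,dl .
\]
This is at most $Cn|X|^2$, since $d_n\int_K|\tau|^{2n}=1$. \qed

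\section{Periods over closed subgroups}

\subsection{Growth of Haar measures}
Put $\Omega=\{g\in G\mid|g|\le2\}$. We regard a Haar measure on a closed subgroup as a measure on $G$. The constants in the next lemma do not depend on the subgroup.

\begin{lemma}\label{L:growth}
There is $a>0$ such that, for every closed subgroup $S$ with left Haar measure $m$, every $g\in G$ and every $R\ge0$,
\begin{equation}\label{E:growth}
 m\{\,s\mid|gs|\le R\,\}\le Ce^{aR}\,m(\Omega).
\end{equation}
Consequently, for all large $n$,
\begin{equation}\label{E:tail}
 \int_{|gs|\ge R}|c_n(gs)|\,dm(s)\le C_n\,e^{-R}\,m(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
A ball of radius $R$ in $G/K$ is covered by at most $Ce^{aR}$ balls of radius one. If the preimage in $G$ of a unit ball contains a point $s\in S$, then it is contained in $s\Omega$. So it has measure at most $m(\Omega)$. This proves \eqref{E:growth}.

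By Proposition \ref{P:est}(1), $|c_n(g)|\le C_ne^{-(a+1)|g|}$ for large $n$. Summing over shells of width one gives \eqref{E:tail}.
\end{proof}

\subsection{Nonvanishing of periods}

\begin{proposition}\label{P:period}
Let $S$ be a closed subgroup of $G$ with left Haar measure $m$, and assume that $\Lambda$ vanishes on $\s_0$. Then there is $N\ge1$ such that
\[
 \int_Sc_n(s)\,dm(s)\ne0
\]
for all large multiples $n$ of $N$.
\end{proposition}

\begin{proof}
The group $T_S=S\cap T$ is compact, and $\Lambda$ vanishes on its Lie algebra. So the character of $T$ with differential $\Lambda$ has a finite order $N$ on $T_S$. If $N$ divides $n$, then $c_n$ is right $T_S$ invariant.

Choose a complement $\m_0$ of $\s_0\cap\tf_0$ in $\s_0$, and a small open ball $V\subset\m_0$ around $0$. The map $(Z,t)\mapsto\exp(Z)t$ identifies $V\times T_S$ with a neighborhood $\mathcal N$ of $T_S$ in $S$. In these coordinates $dm=J(Z)\,dZ\,dt$, with $J$ smooth and positive.

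The closed set $S\setminus\mathcal N$ does not meet $T$, so $r$ has a positive lower bound on it. By Proposition \ref{P:est}(1) and \eqref{E:growth}, its contribution to the integral is $O(e^{-cn})$.

As $\m_0\cap\tf_0=0$, we have $r(\exp Z)\ge c|Z|$ on $V$. Hence
\[
 |c_n(\exp(Z/\sqrt n))|\le Ce^{-c|Z|^2},\qquad Z\in\sqrt n\,V .
\]
Proposition \ref{P:est}(2) and dominated convergence now give
\[
 \lim n^{\dim\m_0/2}\int_Sc_n\,dm
 =J(0)\int_{\m_0}\exp\bigl(-\tfrac12\|Y\e_\Lambda\|^2-\tfrac12\|X\e_\Lambda\|^2\bigr)\,dZ ,
\]
where $Z=Y+X$ and the limit is over multiples of $N$. The right side is positive.
\end{proof}

\subsection{Integral points}
In this subsection the weight is not fixed in advance.

\begin{lemma}\label{L:rational}
Let $S$ be a closed subgroup such that $\s_0^\perp$ contains a regular elliptic element. Then some regular weight vanishes on $\Ad_{g^{-1}}\s_0$ for some $g\in G$.
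\end{lemma}

\begin{proof}
After conjugating $S$, we may assume that a regular $\xi\in\tf_0^*$ vanishes on $\s_0$. Here functionals on $\tf_0$ are extended by zero on $[\tf_0,\g_0]$. Put $\tf_1=\s_0\cap\tf_0$, and let $A\subset\tf_0^*$ be its annihilator. Since $\tf_1$ is the Lie algebra of a closed subgroup of $T$, the real multiples of elements $\sqrt{-1}\,\Lambda\in A$, with $\Lambda$ a weight, are dense in $A$.

Let $L$ be the identity component of the centralizer of $\tf_1$. Consider the map
\[
 L\times A\longrightarrow\bigl((\s_0\cap\lf_0)/\tf_1\bigr)^*,\qquad
 (g,\eta)\longmapsto\eta\circ\Ad_{g^{-1}} .
\]
It vanishes at $(1,\xi)$. Its differential there in the first variable is onto. Indeed, if $Z\in\s_0\cap\lf_0$ and $\xi([\lf_0,Z])=0$, then $Z\in\tf_0$ by regularity, so $Z\in\tf_1$.

Hence for each $\eta\in A$ near $\xi$ there is $g\in L$ such that $\eta\circ\Ad_{g^{-1}}$ vanishes on $\s_0\cap\lf_0$. This functional is fixed by $\exp\tf_1$, so it also vanishes on $[\tf_1,\s_0]$. These two subspaces span $\s_0$. It remains to choose $\eta$ proportional to a weight.
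\end{proof}

\subsection{Limits of conjugates}

\begin{lemma}\label{L:limit}
Let $D\subset G$ be the identity component of a real algebraic subgroup, and let $y_j\in G$. Let $m_j$ be the left Haar measure on $D_j=y_j^{-1}Dy_j$ with $m_j(\Omega)=1$. After passing to a subsequence, there is a closed subgroup $S$ such that
\begin{enumerate}
\item $m_j$ converges vaguely to a left Haar measure $m$ on $S$;
\item $\Ad_{y_j^{-1}}\dd_0$ converges to $\s_0$ in the Grassmannian.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:growth} we may assume that $m_j$ converges vaguely to a measure $m$. Then $m(\Omega)\ge1$. We may also assume that the Lie algebras converge to a subspace $\dd_\infty$, of dimension $p=\dim D$.

Let $S$ be the closed group of elements whose left translation preserves $m$. It contains every limit of elements of the groups $D_j$. In particular it contains $\exp\dd_\infty$ and the support of $m$. So $m$ is a left Haar measure on $S$, and $\dd_\infty\subset\s_0$.

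It remains to show that $\dim S\le p$. Let $\vol_j$ be the volume on $D_j$ induced by a fixed left invariant metric on $G$. Conjugation is linear on matrices. So $D_j$ lies in a complex affine variety of dimension $p$ whose degree does not depend on $j$. B\'ezout's theorem and the Cauchy--Crofton formula give $\vol_j(\Omega)\le C$.

Let $\Omega_\epsilon$ be the image under $\exp$ of the closed ball of radius $\epsilon$ in $\g_0$. For small $\epsilon$ we have $\vol_j(\Omega_\epsilon)\ge c\epsilon^p$. Since $m_j=\vol_j/\vol_j(\Omega)$, we obtain $m(\Omega_\epsilon)\ge c\epsilon^p$. On the other hand $m(\Omega_\epsilon)=O(\epsilon^{\dim S})$. Hence $\dim S\le p$.
\end{proof}

\section{A proof of Theorem \ref{T:ray}}

We return to $H\subset G$, and apply the last two sections to $\wG$ and a regular weight $\Lambda$ of $\wG$.

\subsection{The period kernel}
Let $n$ be so large that \eqref{E:tail} holds. Write $\pi=\pi_n$, $\sigma=\sigma_n$ and $v_n=u\otimes\bar w$, with unit vectors $u$ and $w$. By Lemma \ref{L:growth}, $c_n$ is integrable on $\wG$, and $\la\sigma(\cdot)w,w\ra$ is integrable on $H$. Let $d_\sigma$ be the formal degree of $\sigma$.

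For $A\in\Hom_H(\sigma,\pi|_H)$, define
\[
 f_A(g,h)=\la\pi(g)u,A\sigma(h)w\ra,\qquad(g,h)\in\wG .
\]
This function is bounded and left $D$ invariant. By irreducibility, $f_A=0$ only if $A=0$. For $y,z\in\wG$, put
\[
 \beta(y,z)=\int_Dc_n(z^{-1}xy)\,dx .
\]

\begin{lemma}\label{L:kernel}
Let $A$ run over an orthonormal basis of $\Hom_H(\sigma,\pi|_H)$. Then
\[
 \beta(y,z)=d_\sigma^{-1}\sum_Af_A(y)\overline{f_A(z)},\qquad|\beta(y,z)|\le d_\sigma^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\phi=d_\sigma\overline{\la\sigma(\cdot)w,w\ra}\in L^1(H)$. By Schur orthogonality, $\phi$ is a self adjoint idempotent, and
\[
 \phi*\delta_x*\phi=\la\sigma(x)w,w\ra\,\phi,\qquad x\in H .
\]
So $\pi(\phi)$ is an orthogonal projection. A unit vector in its range has the same diagonal coefficient as $w$, so it equals $Aw$ for some $A$. Conversely every $Aw$ lies in the range. For $y=(g,h)$ and $z=(g',h')$, a change of variable gives
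\[
 d_\sigma\beta(y,z)=\la\pi(\phi)\pi(h^{-1}g)u,\pi(h'^{-1}g')u\ra .
\]
Both assertions follow, since $f_A(y)=\la\pi(h^{-1}g)u,Aw\ra$.
\end{proof}

\subsection{Escaping weights}
Let $y_j$ leave every compact subset of $D\backslash\wG$, with $\kappa_\Lambda(y_j)\to0$. Pass to a subsequence as in Lemma \ref{L:limit}. Then $\Lambda$ vanishes on $\s_0$. Take $N$ from Proposition \ref{P:period}, and fix a large multiple $n$ of $N$, so that \eqref{E:tail} holds and
\[
 I=\int_Sc_n\,dm\ne0 .
\]

The map $x\mapsto y_j^{-1}xy_j$ carries the Haar measure of $D$ to $V_jm_j$, for some number $V_j>0$. By vague convergence and the uniform bound \eqref{E:tail},
\begin{equation}\label{E:diag}
 V_j^{-1}\beta(y_j,y_j)=\int c_n\,dm_j\longrightarrow I .
\end{equation}
Now fix $z\in\wG$. The numbers $R_j=\inf_{x\in D}|z^{-1}xy_j|$ tend to infinity. So \eqref{E:tail} also gives
\begin{equation}\label{E:off}
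 V_j^{-1}|\beta(y_j,z)|=\Bigl|\int c_n(z^{-1}y_js)\,dm_j(s)\Bigr|\le C_ne^{-R_j}\longrightarrow0 .
\end{equation}

Suppose that $[\pi:\sigma]$ is finite. Then the vectors $(f_A(y))_A$, $y\in\wG$, span a finite dimensional space. Choose finitely many points $z_i$ whose vectors span it. By Lemma \ref{L:kernel},
\[
 \beta(y,y)\le C_n\sum_i|\beta(y,z_i)|^2\le C_n\,d_\sigma^{-1}\sum_i|\beta(y,z_i)|
\]
for all $y$. Put $y=y_j$ and divide by $V_j$. Then \eqref{E:diag} and \eqref{E:off} give $I=0$, a contradiction. This proves the first part of Theorem \ref{T:ray}.

\subsection{Weights which do not escape}
Now there are $\eta>0$ and a compact set $\Omega_0\subset\wG$ such that $\kappa_\Lambda\ge\eta$ outside $D\Omega_0$. Let $d_\Pi$ be the formal degree of $\Pi_n$. Schur orthogonality in each of the two factors shows that every $f=f_A$ satisfies
\begin{equation}\label{E:repro}
 f(y)=d_\Pi\int_{\wG}f(yg)\,\overline{c_n(g)}\,dg .
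\end{equation}

Let $y\notin D\Omega_0$. Choose a unit vector $Z\in\Ad_{y^{-1}}\dd_0$ with $|\Lambda(Z)|\ge\eta$. Choose a real $t$ with
\[
 e^{tn\Lambda(Z)}=-1,\qquad|t|\le4/(n\eta).
\]
By Proposition \ref{P:est}(3), the vector $v'=v_n+\Pi_n(\exp tZ)v_n$ has norm $O(n^{-1/2})$, uniformly in $y$. Put
\[
 \psi(g)=\la\Pi_n(g)v_n,v'\ra=c_n(g)+c_n(\exp(-tZ)g).
\]
Since $y\exp(tZ)\in Dy$, formula \eqref{E:repro} gives
\begin{equation}\label{E:two}
 2f(y)=f(y)+f(y\exp tZ)=d_\Pi\int_{\wG}f(yg)\,\overline{\psi(g)}\,dg .
\end{equation}

We claim that $d_\Pi\int|\psi|\le1$ for large $n$, uniformly in $y$. Let $q$ be the number of roots of $\wG$. Harish-Chandra's formula for the formal degree gives $d_\Pi=O(n^{q/2})$. For fixed $R$, the set
\[
 E_R=\{\,g\mid r(g)\le R/\sqrt n\,\}
\]
has volume $O(n^{-q/2})$. By Proposition \ref{P:est}(1) and \eqref{E:growth}, we can fix $R$ such that
\[
 d_\Pi\int_{\wG\setminus E_R}|c_n|\le\tfrac14
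\]
for all large $n$. Put $E=E_R\cup\exp(tZ)E_R$. The complement of $E$ contributes at most $\frac12$ to $d_\Pi\int|\psi|$. By the Cauchy--Schwarz inequality and Schur orthogonality, $E$ contributes at most
\[
 (d_\Pi\vol E)^{1/2}\|v'\|=O(n^{-1/2}).
\]
This proves the claim.

Fix such an $n$. By \eqref{E:two}, $|f|\le\frac12\sup|f|$ outside $D\Omega_0$. Hence $\sup|f|=\max_{\Omega_0}|f|$. Since $c_n$ is integrable, \eqref{E:repro} shows that the functions $f_A$ with $\sup|f_A|\le1$ are equicontinuous. By the Arzel\`a--Ascoli theorem, the normed space of all $f_A$ has a totally bounded unit ball. So it is finite dimensional, and the proof of Theorem \ref{T:ray} is complete. \qed

\section{A proof of Theorem \ref{T:main}}\label{S:main}

The purpose of this section is to construct an escaping weight when there is no open orbit.

\begin{proposition}\label{P:geom}
Assume that $P_H$ has no open orbit on $G/P$. Then there are a regular elliptic element $s\in\wg_0$, elements $s_j\to s$, and a sequence $y_j$ leaving every compact subset of $D\backslash\wG$, such that
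\[
 \Ad_{y_j}s_j\perp\dd_0\qquad\textrm{for all }j .
\]
\end{proposition}

We first prove two lemmas, under the assumption of the proposition. That assumption says that $D$ has no open orbit on $\mathcal F=G/P\times H/P_H$.

\subsection{A nilpotent element}
Let $\mathfrak a_0$ be a maximal abelian subspace of the $(-1)$-eigenspace of $\theta$ in $\dd_0$. For $Y\in\mathfrak a_0$, let $\q_Y\subset\wg_0$ be the sum of the eigenspaces of $\ad Y$ with nonnegative eigenvalues. Then $\q_Y^\perp$ is the sum of those with positive eigenvalues.

We use the Hilbert--Mumford criterion over $\R$ (\cite{Bi}, \cite[Corollary 4.3]{Ke}) in the following form. Suppose that every $D$ invariant polynomial on $\wg_0$ which vanishes at $0$ also vanishes at $e$. Then $e\in\Ad_h\q_Y^\perp$ for some $h\in D$ and $Y\in\mathfrak a_0$.

\begin{lemma}\label{L:nil}
There are a nilpotent $e\in\dd_0^\perp$ and a $D$ invariant polynomial $p$ on $\wg_0$ such that $p(0)=0$, $p(e)\ne0$, and the centralizer $\rr_0$ of $e$ in $\dd_0$ is $\theta$ stable.
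\end{lemma}

\begin{proof}
There are only finitely many subalgebras $\q_Y$. By the Bruhat decomposition, each of the corresponding parabolic subgroups has finitely many orbits $\mathcal C$ on $\mathcal F$. By Sard's theorem, some $b\in\mathcal F$ is not a critical value of any of the action maps
\[
 D\times\mathcal C\longrightarrow\mathcal F .
\]
Let $\q_b$ be the Lie algebra of the stabilizer of $b$. The orbit $Db$ is not open, so there is a nonzero $e\in(\dd_0+\q_b)^\perp$. It is nilpotent, because $\q_b^\perp$ is the nilradical of $\q_b$.

Suppose that $e\in\Ad_h\q_Y^\perp$ with $h\in D$. Let $\mathcal C$ be the orbit through $h^{-1}b$ of the parabolic subgroup with Lie algebra $\q_Y$. The differential of the action map at $(h,h^{-1}b)$ has image
\[
 (\dd_0+\Ad_h\q_Y+\q_b)/\q_b .
\]
This subspace is annihilated by $e$, contrary to the choice of $b$. So a polynomial $p$ as in the statement exists.

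Replace $e$ by a vector of minimal norm in the closure of $\Ad_De$. It is still nilpotent and orthogonal to $\dd_0$, and $p(e)$ is unchanged. For $Z\in\dd_0$ the adjoint of $\ad Z$ is $-\ad\theta Z$. Hence
\[
 |[Z,e]|^2-|[\theta Z,e]|^2=\bigl([[Z,\theta Z],e],\,e\bigr).
\]
The right side is half the derivative of $|\Ad_he|^2$ at $h=1$ in the direction $[Z,\theta Z]$, so it is zero. Thus $\rr_0$ is $\theta$ stable.
\end{proof}

\subsection{An elliptic element}
The centralizer $\mathfrak z_0$ of $\rr_0$ in $\wg_0$ is $\theta$ stable, hence reductive, and it contains $e$. Choose an $\mathfrak{sl}_2$ triple $(e,x,f)$ in $\mathfrak z_0$, with $[x,e]=2e$. Grade $\wg_0$ by the eigenvalues of $\ad x$. Let $\wg_0^{\le}$ be the sum of the components of degree at most zero. Note that $\rr_0$ lies in degree zero.

The next lemma is where we use that $D$ is the diagonal subgroup of $G\times H$.

\begin{lemma}\label{L:ell}
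There is a regular elliptic element $s\in e+\wg_0^{\le}$ with $s\perp\rr_0$.
\end{lemma}

\begin{proof}
Put $\zeta=e-f$. We first find a regular elliptic $\delta$ which commutes with $\zeta$ and is orthogonal to $\rr_0$.

The element $\zeta\in\mathfrak z_0$ generates a compact one parameter group. So it is conjugate, by an element centralizing $\rr_0$, to some $\theta$ fixed element $(\zeta_1,\zeta_2)\in\mathfrak z_0$. It is enough to find $\delta$ for this element. Write $\rr_0$ as the diagonal copy of $\rr_0'\subset\h_0$. Let $\cc_1$ be the centralizer of $\zeta_1$ in $\kk_0$, and $\cc_2$ the centralizer of $\zeta_2$ in $\kk_0\cap\h_0$. Both contain $\rr_0'\cap\kk_0$. Consider the vector space
\[
 M=(\cc_1\oplus\cc_2)\cap\rr_0^\perp .
\]
A pair belongs to $M$ exactly when its two components have opposite projections to $\rr_0'\cap\kk_0$. Hence $M$ projects onto $\cc_1$ and onto $\cc_2$. Since $G$ and $H$ have equal rank, $\cc_1$ contains a Cartan subalgebra of $\g_0$ and $\cc_2$ contains one of $\h_0$. So a generic element of $M$ is regular in both components, and it is elliptic. This gives $\delta$.

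Let $\lf_0$ be the centralizer of $\zeta$. We have the orthogonal decomposition
\[
 \wg_0=\lf_0\oplus[\zeta,\wg_0],
\]
and $\rr_0\subset\lf_0$. The projection of $\wg_0^{\le}$ to $\lf_0$ is onto. For otherwise a nonzero element of $\lf_0$ would be orthogonal to $\wg_0^{\le}$, and so would have only components of negative degree. Its highest component would commute with $e$, which is impossible in negative degree.

Choose $\omega\in\wg_0^{\le}$ which projects to $\delta$, and put $s=\zeta+t\omega$. Then $s\in e+\wg_0^{\le}$. Also $s\perp\rr_0$, since $\zeta$ has no component of degree zero and $B(\omega,\rr_0)=B(\delta,\rr_0)=0$.

The map $(W,Z)\mapsto\Ad_{\exp W}(\zeta+Z)$ from $[\zeta,\wg_0]\times\lf_0$ to $\wg_0$ is a local diffeomorphism at the origin. So for small $t\ne0$, $s$ is conjugate to $\zeta+t\delta_t$, where $\delta_t\in\lf_0$ and $\delta_t\to\delta$ as $t\to0$. The element $\delta_t$ is regular elliptic. Its centralizer is a compact Cartan subalgebra containing $\zeta$. A root which vanishes on $\zeta$ is nonzero on $t\delta_t$. The other roots are bounded away from zero on $\zeta$, and small on $t\delta_t$. Hence $s$ is regular elliptic for small $t\ne0$.
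\end{proof}

\subsection{Proof of Proposition \ref{P:geom}}
Choose a complement $\m_0$ of $\rr_0$ in $\dd_0$. No nonzero element of $\m_0$ commutes with $e$. So the map
\[
 \wg_0\longrightarrow\m_0^*,\qquad W\longmapsto B([W,e],\cdot)
\]
is onto. By the implicit function theorem there is a smooth map $\xi\mapsto W(\xi)\in\wg_0$, defined near $e$, such that
\[
 W(e)=0,\qquad\Ad_{\exp W(\xi)}\xi\perp\m_0 .
\]
Define $\Phi(\xi)\in\rr_0^*$ as the restriction of $B(\Ad_{\exp W(\xi)}\x\i,\cdot)$ to $\rr_0$. Then $\Phi(e)=0$. Since $[e,\rr_0]=0$, the differential of $\Phi$ at $e$ is
\[
 v\longmapsto B(v,\cdot)|_{\rr_0}.
\]

Write $s=e+s^{0}+s^{-1}+\cdots$ according to degree. For $\epsilon>0$ put $a_\epsilon=\exp(-(\log\epsilon)x)$. For $Z\in\rr_0$,
\[
 \xi(\epsilon,Z):=\epsilon^2\Ad_{a_\epsilon}(s+Z)=e+\epsilon^2(s^0+Z)+\epsilon^3s^{-1}+\cdots
\]
is a polynomial in $\epsilon$. So $\epsilon^{-2}\Phi(\xi(\epsilon,Z))$ extends smoothly to $\epsilon=0$. Its value there is
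\[
 B(s^0+Z,\cdot)|_{\rr_0}=B(Z,\cdot)|_{\rr_0},
\]
because $s\perp\rr_0$. The form $B$ is nondegenerate on the $\theta$ stable space $\rr_0$. By the implicit function theorem again, there are $Z_\epsilon\to0$ with $\Phi(\xi(\epsilon,Z_\epsilon))=0$.

Take a sequence $\epsilon_j\to0$, and put
\[
 s_j=s+Z_{\epsilon_j},\qquad y_j=\exp\bigl(W(\xi(\epsilon_j,Z_{\epsilon_j}))\bigr)\,a_{\epsilon_j}.
\]
Then $e_j=\epsilon_j^2\Ad_{y_j}s_j$ is orthogonal to $\m_0$ and to $\rr_0$, hence to $\dd_0$. Moreover $e_j\to e$.

Suppose that $h_jy_j$ is bounded along a subsequence, with $h_j\in D$. Along it,
\[
 p(e_j)=p\bigl(\epsilon_j^2\Ad_{h_jy_j}s_j\bigr)\longrightarrow p(0)=0 ,
\]
whereas $p(e_j)\to p(e)\ne0$. So $y_j$ leaves every compact subset of $D\backslash\wG$. \qed

\subsection{The proof}
Assume condition (2) of Theorem \ref{T:main}. The adjoint of an element of $\Hom_H(\sigma,\pi|_H)$ restricts to a continuous $H$ map $\pi^\infty\to\sigma^\infty$, and it is determined by this restriction. So (1) follows from the theorem of Kobayashi and Oshima quoted in the introduction.

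Assume that (2) fails. Take $s$ and $y_j$ from Proposition \ref{P:geom}, and pass to a subsequence as in Lemma \ref{L:limit}. Since $s_j\perp\Ad_{y_j^{-1}}\dd_0$, we get $s\perp\s_0$. By Lemma \ref{L:rational}, a regular weight $\Lambda$ of $\wG$ vanishes on $\Ad_{g^{-1}}\s_0$ for some $g\in\wG$. Then $\kappa_\Lambda(y_jg)\to0$, so $\Lambda$ is escaping.

By Theorem \ref{T:ray}, $[\pi_n:\sigma_n]=\infty$ for infinitely many $n$. The group $G$ is not compact, since (2) fails. So $\Lambda$ is nonzero on its Cartan subalgebra, and the $\pi_n$ are pairwise inequivalent. \qed

\subsection{Final remarks}
Theorem \ref{T:ray} concerns large parameters only, since Proposition \ref{P:period} is an asymptotic statement. It does not say where on an escaping ray the infinite multiplicities begin. The counterexamples pass at once to finite covers of $G$ and $H$, by pulling back the representations.

The proof also shows where the infinitely many copies of $\sigma_n$ come from. They are detected by the vectors $\Pi_n(y_j)v_n$, which concentrate at points going to infinity in the coadjoint orbit. After rescaling, these points converge to a nilpotent element of $\dd_0^\perp$ at which some invariant polynomial $p$ with $p(0)=0$ is nonzero. By Lemma \ref{L:nil}, such an element exists whenever there is no open orbit.

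\end{document}
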